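# Harmonic volumes and the integral Hodge conjecture for one-cycles on abelian varieties of arbitrary polarization type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beckmann and de Gaay Fortman proved that a principally polarized complex abelian variety $A$ satisfies the integral Hodge conjecture for one-cycles if and only if $A\times\widehat A$ does. We show that this equivalence is false for other polarizations. For a very general $A$ of dimension $g\ge 3$ and of any polarization type, we determine when the conjecture holds on $A\times\widehat A$ at the prime $2$. It always fails if $g\geq 4$, and for $g=3$ it fails exactly when the primitive polarization has even exponent. In particular, some abelian threefolds are not direct summands of products of Jacobians. Furthermore, a very general abelian fourfold of type $(1,1,1,2)$ satisfies the conjecture for one-cycles, while its dual does not. The main tool is a vanishing theorem for harmonic volumes.

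## 1. Introduction

Let $A$ be a complex abelian variety of dimension $g$, with dual $\widehat A$ and Poincaré bundle $\mathcal P_A$. Put
$$\rho_A=c_1(\mathcal P_A)^{2g-1}/(2g-1)!\in H^{4g-2}(A\times\widehat A,\mathbb Z),$$
and consider the following statements.

1. The class $\rho_A$ is algebraic.
2. The class $\mathrm{ch}(\mathcal P_A)\in H^\bullet(A\times\widehat A,\mathbb Z)$ is algebraic.
3. $A\times\widehat A$ satisfies the integral Hodge conjecture for one-cycles.
4. $A$ and $\widehat A$ satisfy the integral Hodge conjecture for one-cycles.

Beckmann and de Gaay Fortman [BdGF, Theorem 1.1] proved that $(1)\Leftrightarrow(2)\Leftrightarrow(3)\Rightarrow(4)$, and that all four are equivalent if $A$ is principally polarized. Voisin [Voi] showed that (3) holds if and only if $A$ is a direct summand of a product of Jacobians. Scavia and Suzuki [SS] extended these results to other fields. They point out that, in the absence of a unimodular divisor class, only the implication towards (4) is known.

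Engel, de Gaay Fortman and Schreieder [EGFS1] then proved that all four statements fail for a very general *principally* polarized $A$ of dimension at least $4$. Odd primes are treated in [EGFS2, ES].

This paper deals with arbitrary polarizations. We take them primitive, so that a type is a sequence $(d_1,\dots,d_g)$ with $1=d_1\mid d_2\mid\dots\mid d_g$. The main result is the following.

**Theorem 1.1.** *Let $(A,L)$ be a very general polarized complex abelian variety of dimension $g\ge3$ and type $(d_1,\dots,d_g)$. The following are equivalent:*

* *(a) Some odd multiple of $\rho_A$ is algebraic.*
* *(b) One has $g=3$, and $d_3$ is odd.*

*In particular, if $g\geq4$, or if $g=3$ and $d_3$ is even, then (1), (2) and (3) fail, and $A$ is not a direct summand of a product of Jacobians.*

Abelian threefolds satisfy the integral Hodge conjecture in every degree [Gra]. Hence **(4) does not imply (1)**. We can say more about the defect. Write $Z^{2k}(X)$ for the group of integral Hodge classes of degree $2k$ on $X$ modulo algebraic classes.

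**Theorem 1.2.** *Let $A$ be a very general abelian threefold of type $(1,d_2,d_3)$. Then $Z^{10}(A\times\widehat A)$ is cyclic. Its order is a multiple of $\gcd(d_3,2)$ and a divisor of $\gcd(d_3,6)$. In particular, if $3\nmid d_3$, then $A$ is a direct summand of a product of Jacobians if and only if $d_3$ is odd.*

We turn to $A$ itself. When $(A,L)$ is very general, its integral Hodge classes of degree $2g-2$ are the multiples of the minimal class
$$\gamma_L=\frac{L^{g-1}}{(g-1)!\,d_1\cdots d_{g-1}}.$$

**Theorem 1.3.** *Let $(A,L)$ be very general of dimension $g\geq4$ and type $(d_1,\dots,d_g)$.*

* *(a) If $d_g/d_{g-2}$ is odd, then the class of every curve on $A$ is an even multiple of $\gamma_L$.*
* *(b) If $g=4$ and $d_4/d_3$ is even, then $A$ satisfies the integral Hodge conjecture for one-cycles.*

Thus a very general fourfold of type $(1,1,1,2)$ satisfies the conjecture for one-cycles, while its dual, of type $(1,2,2,2)$, does not. A very general fourfold of the self-dual type $(1,2,2,4)$ satisfies (4) but not (1).

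**Corollary 1.4.** *In every dimension $g\geq3$ there is an abelian variety that satisfies (4) but none of (1), (2), (3). In every dimension $g\geq4$ there is an abelian variety that satisfies the integral Hodge conjecture for one-cycles and whose dual does not.*

The bound $g\geq 4$ in the second assertion is optimal, by [Gra].

For principal polarizations, Theorem 1.3(a) and the case $g\geq4$ of Theorem 1.1 are due to [EGFS1]. By specialization and odd isogenies, their theorem also gives Theorem 1.1 when four of the $d_i$ have the same $2$-adic valuation. Our proof is independent of theirs and uses no matroids, so it also provides a short new proof of their theorem on curves in very general principally polarized abelian varieties.

The method only detects the prime $2$. For very general $A$, it leaves (1) undecided in two cases: surfaces with $d_2$ even, and threefolds with $d_3$ an odd multiple of $3$. See Remark 5.3.

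The proof runs as follows. Three classes in $H^1(X,\mathbb Z)$ define a map from an abelian variety $X$ to $(\mathbb R/\mathbb Z)^3$. If the image of a one-cycle is a boundary, it encloses a volume in $\mathbb R/\mathbb Z$. This is the harmonic volume of B. Harris [Har]. For suitable triples, a theorem of Nori shows that this volume stays constant as $X$ moves in moduli. Near a suitable cusp the area of the image tends to zero, so the constant is zero. On the other hand, certain sums of seven or nine harmonic volumes depend only on the homology class of the cycle, and they detect its parity. The use of degenerations to compute Abel–Jacobi invariants goes back to Ceresa [Cer], and the collapse of curves near a cusp also underlies [EGFS1].

## 2. Notation

* For an abelian variety $X$, we identify $H^{2\dim X-2}(X,\mathbb Z)$ with $H_2(X,\mathbb Z)=\bigwedge^2H_1(X,\mathbb Z)$. Its Hodge classes are called *curve classes*. An element $\alpha$ of this group is an alternating form on $H^1(X,\mathbb Z)$, by $\alpha(f,f')=\int_\alpha f\cup f'$. We view $f\in H^1(X,\mathbb Z)$ as a homomorphism of real tori $X\to\mathbb R/\mathbb Z$.

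* For $(A,L)$ of type $(d_1,\dots,d_g)$, put $H=H_1(A,\mathbb Z)$. Fix a symplectic basis $e_1,e_1',\dots,e_g,e_g'$ of $H$, with $L(e_i,e'_i)=d_i$. We have $H_1(\widehat A,\mathbb Z)=H^\vee$, and the isogeny $\varphi_L\colon A\to\widehat A$ induces the map $\lambda\colon H\to H^\vee$, $u\mapsto L(u,\cdot)$. Up to global signs, which play no role and which we suppress,
$$\gamma_L=\sum_i\frac{d_g}{d_i}\,e_i\wedge e_i',\qquad \rho_A=\sum_i\big(e_i^\vee\wedge e_i+e_i'^\vee\wedge e_i'\big).\tag{2.1}$$
Thus, as a form on $H^1(A\times\widehat A,\mathbb Z)=H^\vee\oplus H$, we have $\rho_A(u,\phi)=\phi(u)$ for $u\in H$ and $\phi\in H^\vee$.

* We equip $V=H^1(A,\mathbb Q)$ with the symplectic form given by $\langle\phi,\lambda(u)\rangle=\phi(u)$. It is proportional to $\gamma_L$. If $(A,L)$ is very general, its Hodge group is $\mathrm{Sp}(V)$. The curve classes on $A\times\widehat A$ then form the group
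$$\mathbb Z\gamma_L\oplus\mathbb Z\rho_A\oplus\mathbb ZL\ \subset\ {\textstyle\bigwedge^2}H\oplus(H\otimes H^\vee)\oplus{\textstyle\bigwedge^2}H^\vee.\tag{2.2}$$

* In a smooth projective family over an irreducible base, a flat integral class that is algebraic on a very general fibre is algebraic on every fibre. We refer to this as *specialization*.

## 3. Harmonic volumes and one-cycles on abelian varieties

This section contains the topological facts about harmonic volumes that we need, followed by the vanishing theorem. They are combined in Section 4.

### 3.1. Harmonic volumes on real tori

Let $T=\Lambda_{\mathbb R}/\Lambda$ be a real torus. Let $Z=\sum_\nu n_\nu[C_\nu\to T]$ be an integral combination of smooth maps from closed oriented surfaces, with class $\alpha\in\bigwedge^2\Lambda$. A triple $f=(f_1,f_2,f_3)$ in $\Lambda^\vee$ defines a map $f\colon T\to(\mathbb R/\mathbb Z)^3$.

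Call $f$ *$\alpha$-isotropic* if $\alpha(f_i,f_j)=0$ for all $i,j$. In that case $f_*Z=\partial c$ for a smooth integral $3$-chain $c$. The *harmonic volume*
$$I_Z(f)=\int_c dt_1\wedge dt_2\wedge dt_3\ \in\mathbb R/\mathbb Z$$
does not depend on $c$.

For a curve in its Jacobian, the next lemma is familiar from the theory of iterated integrals [Har, Pul]. We give a direct proof.

**Lemma 3.1.** *There is a trilinear map $[\,\cdot\,;\cdot\,,\cdot\,]\colon(\Lambda^\vee)^3\to\mathbb R/\mathbb Z$ that agrees with $I_Z$ on $\alpha$-isotropic triples and satisfies*
$$[x;y,y]=\tfrac12\alpha(x,y),\qquad [x;y,z]=-[x;z,y]\qquad\text{for all }x,y,z\in\Lambda^\vee.\tag{3.1}$$

*Proof.* For $a,b,c\in\Lambda$, let $(a|b)$ be the image in $T$ of the affine triangle with vertices $0,a,a+b$. Define $(a|b|c)$ in the same way. Such simplices form the bar complex of $\Lambda$, which computes $H_\bullet(T,\mathbb Z)$. We may therefore write
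$$Z=R+\partial D,\qquad R=\sum_k m_k\,(a^k|b^k),$$
with $R$ a cycle and $D$ a smooth $3$-chain.

For $a,b\in\mathbb Z^3$, put
$$h(a,b)=\tfrac12a_2a_3b_1+\tfrac16(a_1+2b_1)(a_3b_2-a_2b_3).$$
Expanding gives
$$h(b,c)-h(a+b,c)+h(a,b+c)-h(a,b)=\tfrac16\det(a,b,c)-a_2b_3c_1.$$
The left side is $h(\partial(a|b|c))$, and $\frac16\det(a,b,c)$ is the signed volume of $(a|b|c)$. So the volume of any $3$-chain in the bar complex of $\mathbb Z^3$ is congruent modulo $\mathbb Z$ to the value of $h$ on its boundary. Define
$$[f_1;f_2,f_3]=\int_D df_1\wedge df_2\wedge df_3+\sum_km_k\,h\big(f(a^k),f(b^k)\big)\mod\mathbb Z.$$
Each monomial of $h$ contains each of the indices $1,2,3$ once, so this expression is trilinear.

If $f$ is $\alpha$-isotropic, then $f_*R$ is a boundary in the bar complex of $\mathbb Z^3$. Hence $[f_1;f_2,f_3]=I_Z(f)$.

Finally, since $n^2\equiv n \pmod 2$ for every integer $n$,
$$[x;y,y]=\tfrac12\sum_km_k\,y(a^k)^2x(b^k)=\tfrac12\sum_km_k\,y(a^k)x(b^k)=\tfrac12\alpha(y,x)$$
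in $\mathbb R/\mathbb Z$. This is the first identity in (3.1). Its right side is additive in $y$, which gives the second. ∎

**Lemma 3.2.** *If $f$ is $\alpha$-isotropic, then the distance from $I_Z(f)$ to $0$ in $\mathbb R/\mathbb Z$ is at most*
$$\mathrm{area}_f(Z):=\sum_\nu|n_\nu|\sum_{i<j}\int_{C_\nu}|df_i\wedge df_j|.$$

*Proof.* Write $f_*Z=\partial c$. Let $N(t)\in\mathbb Z$ be the signed number of preimages of $t\in(\mathbb R/\mathbb Z)^3$ in $c$. The function $N$ is defined almost everywhere, it is integrable, and $\int_c\theta=\int N\theta$ for every $3$-form $\theta$.

For a smooth function $\psi$, Stokes' theorem gives
$$\int N\,\partial_1\psi\,dt=\int_Z(\psi\circ f)\,df_2\wedge df_3,$$
and similarly for $\partial_2$ and $\partial_3$. So the distributions $\partial_iN$ are measures, and their total masses add up to at most $\mathrm{area}_f(Z)$. It follows that
$$\|N(\cdot+v)-N\|_{L^1}\le\mathrm{area}_f(Z)\qquad\text{for all }v\in[0,1]^3.$$
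Averaging over $v$ gives $\|N-\int N\|_{L^1}\le\mathrm{area}_f(Z)$. Since $N$ takes integer values and $\int N$ represents $I_Z(f)$, the lemma follows. ∎

### 3.2. Two identities

In this subsection $[\,\cdot\,;\cdot\,,\cdot\,]$ is any trilinear map satisfying (3.1). Indices are taken modulo $3$.

**Lemma 3.3.** *Let $x_1,x_2,x_3,y_1,y_2,y_3\in\Lambda^\vee$ satisfy $\alpha(x_i,y_j)=m\delta_{ij}$, and put $x=x_1+x_2+x_3$. Then*
$$[x;y_1-y_2,y_2-y_3]+\sum_i[x_i+x_{i+1};y_i-y_{i+1},y_{i+2}]+\sum_i[x_{i+2};y_i,y_{i+1}]=\frac m2 .$$
*In each of these seven triples, the first entry is $\alpha$-orthogonal to the other two.*

*Proof.* By (3.1), the first term equals
$$\sum_i[x;y_i,y_{i+1}]-[x;y_2,y_2]=\sum_i[x;y_i,y_{i+1}]+\frac m2.$$
The middle sum equals
$$-\sum_i\big([x_i+x_{i+1};y_{i+2},y_i]+[x_i+x_{i+1};y_{i+1},y_{i+2}]\big)=-\sum_i[x+x_{i+2};y_i,y_{i+1}].$$
Adding these to the last sum gives the identity. The orthogonality is immediate. ∎

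The second identity detects a non-principal polarization. Let $g\geq2$ and $d=d_g$. Put
$$u_1=e_1,\quad u_2=e_1',\quad u_3=-e_1-e_1',\qquad v_1=e_g,\quad v_2=e_g',\quad v_3=-e_g-e_g'.$$
Define elements of $H^\vee$ by $x_i=\lambda(u_i)$ and $y_j=\lambda(v_j)/d$. Each of the four families $(u_i)$, $(v_j)$, $(x_i)$, $(y_j)$ has sum zero. Moreover,
$$x_i(u_i)=y_j(v_j)=0,\qquad x_{i-1}(u_i)=y_{j-1}(v_j)=1,\qquad x_i(v_j)=y_j(u_i)=0.\tag{3.2}$$

**Lemma 3.4.** *Let $T=A\times\widehat A$ and $\alpha=m\rho_A$. Then*
$$\sum_{i,j}\,[\,u_i+v_j\,;\ x_i+dy_j,\ x_{i-1}-y_{j-1}\,]=\frac{(d-1)m}2.$$
*Each of these nine triples has the form $(u;\lambda(u),\phi)$ with $\phi(u)=0$.*

*Proof.* Expand the left side by trilinearity. A term involving both $i$ and $j$ has exactly one entry that depends on $i$, or exactly one that depends on $j$. It therefore disappears on summation. What remains is
$$3\sum_i[u_i;x_i,x_{i-1}]-3d\sum_j[v_j;y_j,y_{j-1}].$$
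Substitute $x_3=-x_1-x_2$ and use (3.1) and (3.2):
$$[u_1;x_1,x_3]=[u_1;x_2,x_1]-\tfrac m2x_1(u_1)=[u_1;x_2,x_1],$$
$$[u_3;x_3,x_2]=[u_3;x_2,x_1]-\tfrac m2x_2(u_3)=[u_3;x_2,x_1]+\tfrac m2.$$
Hence $\sum_i[u_i;x_i,x_{i-1}]=[u_1+u_2+u_3;x_2,x_1]+m/2=m/2$. The same computation applies to the sum over $j$. The total is $3(1-d)m/2$, which equals $(d-1)m/2$ in $\mathbb R/\mathbb Z$.

The last assertion follows from (3.2). ∎

### 3.3. Vanishing of harmonic volumes

Let $X=A\times\widehat A$. We identify $H^1(X,\mathbb Q)$ with $V\oplus V$ by $(\phi,u)\mapsto(\phi,\lambda(u))$. This is an isomorphism of Hodge structures.

**Definition 3.5.** A triple $(f_1,f_2,f_3)$ in $H^1(X,\mathbb Z)$ is *admissible* if there is an isotropic subspace $W\subset V$ with $\dim W<g$ such that all $f_i$ lie in $W\oplus W$.

For a partition $\mu$ with at most $g$ parts, let $V_\mu$ be the irreducible representation of $\mathrm{Sp}(V)$ with highest weight $\mu$. Let $\mathbb H_g$ be the Siegel space. We use the following theorem of Nori [Nor]. A proof is also given by Keast and Kerr; see the first theorem in the introduction of [KK], together with [KK, Proposition 2.3].

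**Theorem 3.6 (Nori).** *Let $g\geq3$, and let $\Gamma\subset\mathrm{Sp}(V)$ be a torsion-free congruence subgroup. Let $S$ be a connected algebraic variety, étale over $\Gamma\backslash\mathbb H_g$. Let $\mu$ be a partition of $3$ with fewer than $g$ parts. Then every horizontal normal function on $S$ for the variation of Hodge structure attached to $V_\mu$ is torsion.*

The only excluded partition is $\mu=(1,1,1)$ for $g=3$, which carries the normal function of the Ceresa cycle.

**Proposition 3.7.** *Let $(A,L)$ be very general of dimension $g\geq3$ and of any type. Let $\alpha$ be an algebraic curve class on $X=A\times\widehat A$. Then there is a trilinear map $H^1(X,\mathbb Z)^3\to\mathbb R/\mathbb Z$ that satisfies (3.1) and vanishes on every admissible triple.*

*Proof.* **Step one: spreading out.** Let $M=\Gamma\backslash\mathbb H_g$ be a connected fine moduli space of abelian varieties of the given type with level structure. Let $\mathcal X\to M$ be the fibre product of the universal family and its dual.

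As $(A,L)$ is very general, the curve classes on $X$ are $\mathrm{Sp}(V)$-invariant. For the same reason, each curve on $X$ lies in a component of the relative Hilbert scheme that dominates $M$. Hence $\alpha$ is the class of a one-cycle on the geometric generic fibre of $\mathcal X$. Normalize the components of this cycle and spread them out. We obtain:

* a connected finite étale cover $S$ of a dense Zariski open subset $U\subset M$;
* smooth projective families of curves $\mathcal C_\nu\to S$, with $S$-morphisms $\mathcal C_\nu\to\mathcal X_S$;
* integers $n_\nu$ such that $Z_s=\sum n_\nu[\mathcal C_{\nu,s}\to\mathcal X_s]$ has class $\alpha$ for all $s\in S$.

The preimage $\mathbb H^\circ\subset\mathbb H_g$ of $U$ is the complement of a proper analytic subset, so it is dense and connected. Fix a connected component $\widetilde S$ of $S\times_U\mathbb H^\circ$. It is a covering space of $\mathbb H^\circ$, and so maps onto $\mathbb H^\circ$.

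Over $\mathbb H_g$, the family $\mathcal X$ is the fixed real torus underlying $X$, with a varying complex structure $J_\tau$. Thus $(Z_s)_{s\in\widetilde S}$ is a smooth family of two-cycles on a fixed torus. The classes $\alpha_\nu$ of the curves $\mathcal C_{\nu,s}$ do not depend on $s$.

Let $f$ be an admissible triple, with $W$ as in Definition 3.5. We will show that $f$ is $\alpha$-isotropic and that $I_{Z_s}(f)=0$ for every $s\in\widetilde S$. Since $\widetilde S$ does not depend on $f$, Lemma 3.1 applied to any one $Z_s$ will then prove the proposition.

**Step two: the area becomes small.** Choose a symplectic basis $p_1,\dots,p_g,q_1,\dots,q_g$ of $V$ such that $W$ lies in the span of the $p_i$. After changing the sign of $q$ if necessary, the points of $\mathbb H_g$ are the complex structures $J_\tau$ on $H_{\mathbb R}$ with holomorphic coordinates
$$z=q+\tau p,\qquad \tau={}^t\tau,\quad \operatorname{Im}\tau>0.$$
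From $p=(\operatorname{Im}\tau)^{-1}\operatorname{Im}z$ and $z\circ J_\tau=\sqrt{-1}\,z$ we get
$$p\circ J_\tau=(\operatorname{Im}\tau)^{-1}\big(q+(\operatorname{Re}\tau)\,p\big).$$
Choose $\tau_k\in\mathbb H^\circ$ with $\tau_k-\sqrt{-1}\,k\cdot 1_g\to0$, and choose $s_k\in\widetilde S$ above $\tau_k$. Since $f_i\in W\oplus W$, we have
$$f_i\circ J_{\tau_k}\longrightarrow0\quad\text{in }H^1(X,\mathbb R).$$

On a Riemann surface, $|df_i\wedge df_j|\le\frac12(df_i\wedge *df_i+df_j\wedge*df_j)$. The maps $\mathcal C_{\nu,s_k}\to \mathcal X_{s_k}$ are holomorphic, so $*df_i$ is the pullback of the invariant form $-df_i\circ J_{\tau_k}$. Therefore
$$\mathrm{area}_f(Z_{s_k})\le\sum_\nu|n_\nu|\sum_{i=1}^3\big|\alpha_\nu(f_i,f_i\circ J_{\tau_k})\big|\longrightarrow0.$$
Since $|\alpha(f_i,f_j)|\le\mathrm{area}_f(Z_{s_k})$, the triple $f$ is $\alpha$-isotropic. By Lemma 3.2,
$$I_{Z_{s_k}}(f)\longrightarrow0.\tag{3.3}$$

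**Step three: the volume is constant.** Let $E\subset H^3(X,\mathbb Q)$ be the sum of the $V_\mu$-isotypic components, where $\mu$ runs over the partitions of $3$ with fewer than $g$ parts. It defines a subvariation of Hodge structure.

We claim that $\omega=f_1\wedge f_2\wedge f_3$ lies in $E$. Since $W$ is isotropic, every symplectic contraction vanishes on $W^{\otimes3}$. Moreover, $W^{\otimes3}$ is a sum of Schur modules $\mathbb S_\mu W$, where $\mu$ has at most $\dim W<g$ parts. By Weyl's construction [FH, §17.3], the subspace of $\mathbb S_\mu V$ killed by all contractions is $V_\mu$. So $W^{\otimes3}$ lies in a sum of copies of such $V_\mu$. The class $\omega$ is the image of an element of $(W\oplus W)^{\otimes3}$ under an equivariant map, and the claim follows.

The cycles $Z_s-[-1]_*Z_s$ are homologically trivial, so they define a horizontal normal function on $S$. As a real torus, the intermediate Jacobian of one-cycles is $\mathrm{Hom}(H^3(X,\mathbb Z),\mathbb R/\mathbb Z)$. In this description, the Abel–Jacobi invariant is given by integrating invariant $3$-forms over a bounding chain. Since $-1$ reverses the orientation of $(\mathbb R/\mathbb Z)^3$, its value on $\omega$ is $2I_{Z_s}(f)$.

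By Theorem 3.6, the restriction of this normal function to $E\cap H^3(X,\mathbb Z)$ is killed by some integer $N\geq1$. Hence $2N\cdot I_{Z_s}(f)=0$ for all $s\in\widetilde S$. The function $s\mapsto I_{Z_s}(f)$ is continuous and $\widetilde S$ is connected, so it is constant. By (3.3), the constant is zero. ∎

## 4. The integral Hodge conjecture for one-cycles on very general abelian varieties

### 4.1. Proof of the main theorem

We first record two ways of producing algebraic classes. The first is a variant of Grabowski's isogeny argument [Gra]. The second is the analogue, for an arbitrary polarization, of an identity in [BdGF, §3.2].

**Lemma 4.1.** *Let $(A,L)$ be any polarized abelian variety of type $(d_1,\dots,d_g)$.*

1. *Let $(d_1',\dots,d_g')$ be a type such that $d_g'/d_i'$ divides $d_g/d_i$ for all $i$. Then there are $(A',L')$ of that type and an isogeny $\pi\colon A'\to A$ with $\pi_*\gamma_{L'}=\gamma_L$.*
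2. *If $\gamma_L$ is algebraic, then $d_g\,\rho_A$ is algebraic.*

*Proof.* 1. Put $c_i=(d_g/d_i)/(d'_g/d'_i)$. Let $A'\to A$ correspond to the sublattice of $H$ spanned by the $c_ie_i$ and the $e_i'$. The form $L'=(d'_g/d_g)L$ satisfies $L'(c_ie_i,e_i')=d_i'$, so it is a polarization of the required type. By (2.1), $\pi_*\gamma_{L'}=\gamma_L$.

2. We have $\lambda(e_i)=d_ie_i'^\vee$ and $\lambda(e_i')=-d_ie_i^\vee$. So (2.1) gives
$$(\mathrm{id},\varphi_L)_*\gamma_L-(\mathrm{id},0)_*\gamma_L-(0,\varphi_L)_*\gamma_L=d_g\,\rho_A.\qquad∎$$

*Proof of Theorem 1.1.* Suppose that (b) holds. Principally polarized abelian threefolds are products of Jacobians, so $\gamma_L$ is algebraic by Lemma 4.1.1. By Lemma 4.1.2, the odd multiple $d_3\rho_A$ is algebraic.

Conversely, suppose that $\alpha=m\rho_A$ is algebraic and that (b) fails. We must show that $m$ is even. Let $[\,\cdot\,;\cdot\,,\cdot\,]$ be the map given by Proposition 3.7.

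*Case $g\ge 4$.* For $i=1,2,3$, take $x_i=e_i\in H$ and $y_i=e_i^\vee\in H^\vee$. Then $\alpha(x_i,y_j)=m\delta_{ij}$. Each of the seven triples in Lemma 3.3 has the form $(u;\phi,\psi)$, where $\phi(u)=\psi(u)=0$ and $\phi,\psi$ lie in the isotropic subspace spanned by $e_1^\vee,e_2^\vee,e_3^\vee$. So $\lambda(u),\phi,\psi$ span an isotropic subspace of dimension at most $3<g$. All seven triples are therefore admissible, and Lemma 3.3 gives $m/2=0$ in $\mathbb R/\mathbb Z$.

*Case $g=3$ and $d_3$ even.* Each of the nine triples in Lemma 3.4 has the form $(u;\lambda(u),\phi)$ with $\phi(u)=0$. The vectors $\lambda(u)$ and $\phi$ span an isotropic subspace of dimension at most $2<g$. All nine triples are therefore admissible, and Lemma 3.4 shows that $(d_3-1)m$ is even. Hence $m$ is even.

The last assertion of the theorem follows from [BdGF, Theorem 1.1] and [Voi]. ∎

**Remark 4.2.** For principal polarizations, [BdGF, Theorem 1.1] lists three further conditions equivalent to (1): algebraicity of the minimal class, stability of algebraic classes under divided powers, and algebraicity of $c_1(\mathcal P_A)^{2g-2}/(2g-2)!$. A very general threefold with $d_3$ even satisfies the first two, because it satisfies the integral Hodge conjecture. So neither implies (1) in general. It does not satisfy the third, because $c_1(\mathcal P_A)\cdot c_1(\mathcal P_A)^4/4!=5\rho_A$.

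### 4.2. The minimal class and duality

*Proof of Theorem 1.3.* (a) Suppose that $n\gamma_L$ is algebraic, and let $\alpha$ be its pushforward along $A\times\{0\}\subset A\times\widehat A$. For $i=1,2,3$ and $k=g-3+i$, define elements of $H^\vee$ by
$$x_i=(d_k/d_{g-2})\,e_k^\vee,\qquad y_i=e_k'^\vee.$$
Then $\alpha(x_i,y_j)=m\delta_{ij}$, with $m=n\,d_g/d_{g-2}$.

Each of the seven triples in Lemma 3.3 is $\gamma_L$-isotropic. It therefore spans an isotropic subspace of $V$ of dimension at most $3<g$, and is admissible. By Proposition 3.7 and Lemma 3.3, $m$ is even. Since $d_g/d_{g-2}$ is odd, $n$ is even.

(b) We show that $\gamma_L$ is algebraic on every polarized fourfold with $d_4/d_3$ even. By Lemma 4.1.1, it suffices to treat the type $(1,1,1,2)$.

Let $C$ be a double cover of a curve of genus $3$, branched at four points. Its Prym variety $P\subset JC$ has dimension $4$, and the theta divisor induces on $P$ a polarization $\Xi$ of type $(1,2,2,2)$. Consider the composition
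$$C\longrightarrow JC\cong\widehat{JC}\longrightarrow\widehat P.$$
Its class is the form on $H^1(\widehat P,\mathbb Z)=H_1(P,\mathbb Z)$ obtained by restricting the intersection form of $C$. Up to sign, this class is
$$\Xi\in H^2(P,\mathbb Z)=H_2(\widehat P,\mathbb Z).$$

A general polarized fourfold of type $(1,2,2,2)$ is such a Prym variety, by Nagaraj–Ramanan [NR]; see also Bardelli–Ciliberto–Verra [BCV]. By specialization, $\Xi$ is an algebraic curve class on $\widehat P$ for every $(P,\Xi)$ of this type.

If $(A,L)$ has type $(1,1,1,2)$, then by (2.1) the class $\gamma_L\in H_2(A,\mathbb Z)=H^2(\widehat A,\mathbb Z)$ is, up to sign, a polarization of type $(1,2,2,2)$ on $\widehat A$. Taking $P=\widehat A$ finishes the proof. ∎

*Proof of Corollary 1.4.* Let $E$ be an elliptic curve and $B$ a simple abelian variety of dimension greater than one. Since $\mathrm{Hom}(B,E)=0$, every curve class on $B\times E^r$ is a sum of curve classes on $B$ and on $E^r$. The latter are algebraic by [BdGF, Theorem 1.2]. Hence $B\times E^r$ satisfies the conjecture for one-cycles if and only if $B$ does. Moreover, if $B\times E^r$ is a direct summand of a product of Jacobians, then so is $B$.

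For the first assertion, take $B$ very general of type $(1,1,2)$ and apply Theorem 1.1. For the second, take $B$ very general of type $(1,1,1,2)$. Then $\widehat B$ is very general of type $(1,2,2,2)$, and Theorem 1.3 applies to both. ∎

## 5. The minimal Poincaré class up to factor $n$

Let $n(A)$ be the order of $\rho_A$ in $Z^{4g-2}(A\times\widehat A)$. Theorem 1.1 gives a lower bound for it. We now give upper bounds, valid for every $A$.

**Proposition 5.1.** *Let $(A,L)$ be a polarized abelian variety of type $(d_1,\dots,d_g)$.*

1. *If $A$ satisfies the integral Hodge conjecture for one-cycles, then $n(A)$ divides $d_g$.*
2. *If $g=2$, then $n(A)$ divides $\gcd(d_2,2)$.*
3. *If $g=3$, then $n(A)$ divides $\gcd(d_3,6)$.*

*Proof.* The first statement is Lemma 4.1.2, and it applies whenever $g\le3$. It remains to show that $2\beta$ is algebraic for every curve class $\beta$ on an abelian fourfold, and that $6\beta$ is algebraic for every curve class $\beta$ on an abelian sixfold. We then take $\beta=\rho_A$.

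Fix a polarization $L_0$ on the fourfold or sixfold. For large $k$, the inverse of the alternating form $\beta+k\gamma_{L_0}$ is a rational multiple of a primitive polarization $L_1$. Since $\gamma_{L_1}$ is indivisible, $\beta+k\gamma_{L_0}$ is an integer multiple of $\gamma_{L_1}$. By Lemma 4.1.1, $\beta$ is thus an integral combination of pushforwards of minimal classes of principal polarizations.

Twice such a class is algebraic in dimension $4$, because a general principally polarized fourfold is a Prym variety [Bea]. Six times such a class is algebraic in dimension $6$, because a general principally polarized sixfold is a Prym–Tyurin variety of exponent $6$ [ADFIO]. Both facts extend to all members by specialization. ∎

*Proof of Theorem 1.2.* In (2.2), the classes $\gamma_L$ and $L$ come from the threefolds $A$ and $\widehat A$, so they are algebraic. Hence $Z^{10}(A\times\widehat A)$ is cyclic of order $n(A)$. The bounds follow from Theorem 1.1 and Proposition 5.1.3. The last assertion follows from [Voi]. ∎

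**Remark 5.2.** By Proposition 5.1.1, statements (1)–(4) remain equivalent whenever the exponents $d_g$ of the polarizations of $A$ have no common factor. The factor $d_g$ in that proposition cannot be removed: a very general $A$ of type $(1,1,2)$ or $(1,1,1,2)$ satisfies its hypothesis and has $n(A)=d_g=2$.

**Remark 5.3.** The following cases are not settled here.

1. For a very general abelian surface with $d_2$ even, we only know that $n(A)\in\{1,2\}$. Lemma 3.4 and the area estimate still apply, but Theorem 3.6 does not cover $V_{(2,1)}$ when $g=2$. The smallest dimension in which (4) fails to imply (1) is therefore $2$ or $3$.
2. For a very general threefold with $3\mid d_3$, we do not know whether $3$ divides $n(A)$.
3. Theorem 1.3 decides the conjecture for one-cycles on very general fourfolds of every type, except those with $d_4/d_3$ odd and $d_3/d_2$ even. By Lemma 4.1.1, a positive answer for the type $(1,1,2,2)$ would settle all of these. For $g\geq5$, the theorem says nothing when $d_g/d_{g-2}$ is even.

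## References

[ADFIO] V. Alexeev, R. Donagi, G. Farkas, E. Izadi, A. Ortega, *The uniformization of the moduli space of principally polarized abelian 6-folds*, J. reine angew. Math. 761 (2020).

[BCV] F. Bardelli, C. Ciliberto, A. Verra, *Curves of minimal genus on a general abelian variety*, Compositio Math. 96 (1995).

[Bea] A. Beauville, *Prym varieties and the Schottky problem*, Invent. Math. 41 (1977).

[BdGF] T. Beckmann, O. de Gaay Fortman, *Integral Fourier transforms and the integral Hodge conjecture for one-cycles on abelian varieties*, Compositio Math. 159 (2023).

[Cer] G. Ceresa, *$C$ is not algebraically equivalent to $C^-$ in its Jacobian*, Ann. of Math. 117 (1983).

[EGFS1] P. Engel, O. de Gaay Fortman, S. Schreieder, *Matroids and the integral Hodge conjecture for abelian varieties*, arXiv:2507.15704.

[EGFS2] P. Engel, O. de Gaay Fortman, S. Schreieder, *Optimality of the Prym–Tyurin construction for $\mathcal A_6$*, arXiv:2512.04902.

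[ES] P. Engel, S. Schreieder, *On the degree of subvarieties on abelian varieties*, arXiv:2606.31894.

[FH] W. Fulton, J. Harris, *Representation Theory*, Graduate Texts in Mathematics 129, Springer, 1991.

[Gra] C. Grabowski, *On the integral Hodge conjecture for 3-folds*, PhD thesis, Duke University, 2004.

[Har] B. Harris, *Harmonic volumes*, Acta Math. 150 (1983).

[KK] R. Keast, M. Kerr, *Normal functions over locally symmetric varieties*, SIGMA 14 (2018), 116.

[NR] D. S. Nagaraj, S. Ramanan, *Polarisations of type $(1,2,\dots,2)$ on abelian varieties*, Duke Math. J. 80 (1995).

[Nor] M. V. Nori, *Algebraic cycles and Hodge theoretic connectivity*, Invent. Math. 111 (1993).

[Pul] M. J. Pulte, *The fundamental group of a Riemann surface: mixed Hodge structures and algebraic cycles*, Duke Math. J. 57 (1988).

[SS] F. Scavia, F. Suzuki, *On direct summands of products of Jacobians over arbitrary fields*, arXiv:2507.09821.

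[Voi] C. Voisin, *Cycle classes on abelian varieties and the geometry of the Abel–Jacobi map*, Pure Appl. Math. Q. 20 (2024).
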